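# A Predictable Knockoff Procedure for Exact Inference in Regression with Feedback

Claude

*Autonomous unpublished manuscript*

> **Abstract.** Exact inference for a regression coefficient is classical when the regressors are independent of the errors. In time series and adaptively collected data, however, past errors feed back into future regressors. In this paper, we determine how many regressors can be adjusted for when this feedback is unrestricted and the errors are Gaussian. We construct regression weights one observation at a time, and obtain confidence bounds that are valid in finite samples under every feedback mechanism. With $n$ observations and $p$ regressors from a stable autoregression, the bounds are asymptotically as short as least squares bounds whenever $n/(p\log p)\to\infty$. We then study independent Gaussian regressors with $n\sim\gamma p\log p$. The effective sample size is $n-p\log p$ if $\gamma>1$, and the accuracy is $p^{-\gamma/2+o(1)}$ if $\gamma<1$. Matching lower bounds show that no valid test can do better. The construction also gives a knockoff filter with finite-sample false discovery rate control under arbitrary feedback.

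## 1 Introduction

Many data sets are generated sequentially, and earlier outcomes influence later regressors. Policy responds to past output, and an adaptive experiment responds to past rewards. Least squares remains asymptotically normal under such feedback if the dimension is fixed and the design stabilizes (Lai and Wei, 1982), but it is biased in finite samples (Stambaugh, 1999). Exact methods exist for particular dynamic models (Dufour and Kiviet, 1998). For unrestricted feedback, the standard finite-sample tool is the self-normalized confidence ellipsoid (Abbasi-Yadkori et al., 2011). Its projection on one coefficient is wider than the classical interval by a factor of order at least $\sqrt p$.

The difficulty grows with the number of regressors. Mikusheva and Sølvsten (2025) showed that feedback can bias least squares by an amount of order $p/n$, which exceeds the standard error once $p\gg\sqrt n$. They corrected this bias for linear feedback that lasts finitely many periods. This leaves a basic question open: *how many regressors can be adjusted for, at the classical accuracy, when nothing is assumed about the feedback?*

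The closest methods are those of online debiasing. Deshpande et al. (2018) introduced predictable weights computed by a ridge recursion, and showed that the bias decays exponentially under sufficient exploration. Khamaru et al. (2021) and Ying et al. (2023) developed related estimators, and Deshpande et al. (2023) treated sparse models. Their coverage guarantees are asymptotic, and the first two of these methods inflate the variance by a logarithmic factor. On the negative side, Lattimore (2023) and Lin et al. (2023) constructed adaptive designs on which the error for one coordinate grows with the dimension. To our knowledge, no earlier result identifies the sample size at which feedback becomes harmless.

In this paper, we answer the question for the linear model
$$y_t=x_t^\top\beta+\varepsilon_t,\qquad t=1,\dots,n,\tag{1.1}$$
where $x_t\in\mathbb R^p$ may depend on the past in any way, and $\varepsilon_t$ is $N(0,\sigma^2)$ given $x_t$ and the past. Our confidence bounds are valid for every such model. If the regressors happen to be independent standard Gaussian vectors and $p\to\infty$, their accuracy for one coefficient is as follows.

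| Limit $\gamma$ of $n/(p\log p)$ | Accuracy |
|---|---|
| $\gamma=\infty$ | standard error $\sigma/\sqrt n$ |
| $1<\gamma<\infty$ | standard error $\sigma/\sqrt{n-p\log p}$ |
| $0<\gamma<1$ | error $\sigma p^{-\gamma/2+o(1)}$ |

The first row is the classical optimum, and we prove that the other two cannot be improved. Adjusting for $p$ exogenous regressors costs about $p$ observations. Under unrestricted feedback it costs $p\log p$.

A related method is the generalized knockoff (GKnockoff) of Liu, Sun and Ke (2021), which extends the filter of Barber and Candès (2015) to linear contrasts. It projects out the nuisance directions and builds features with a prescribed Gram matrix, so that the transformed errors have a known law despite their dependence. It appends dummy observations when the sample is too short. The method requires a design independent of the errors. Knockoffs for time series (Chi et al., 2025) have so far relied on the covariate distribution and on asymptotics.

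There are two obstacles. First, the knockoff weight of an observation depends on later regressors, and hence on that observation's own error. We use a recursion whose Gram matrix obeys a deterministic bound. Second, a sharp lower bound needs a feedback mechanism that erases the information in almost $p\log p$ observations without being detected. We construct one by tilting each regressor slightly toward the current estimation error.

### 1.1 Notations

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\preceq$ for the semidefinite order. For a matrix $B$, let $|B|=(BB^\top)^{1/2}$. The matrix $X$ has rows $x_t^\top$, and $e_1$ is the first coordinate vector. The standard normal distribution function is $\Phi$, and $z_\alpha=\Phi^{-1}(1-\alpha)$. The $N(0,v)$ density is $\varphi_v$, and $\chi_k^2(\delta)$ is the $\delta$-quantile of the $\chi^2_k$ law.

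### 1.2 Organization of the paper

Section 2 introduces the procedure and establishes its validity and power. Section 3 treats the regime $n\asymp p\log p$ and gives the lower bounds. Section 4 concludes. All proofs are in the Supplementary Material.

## 2 A predictable knockoff framework

### 2.1 Problem setup

Let $(\mathcal F_t)$ be a filtration. We assume that $x_t$ is $\mathcal F_{t-1}$-measurable, that $\varepsilon_t$ is $\mathcal F_t$-measurable, and that $\varepsilon_t\mid\mathcal F_{t-1}\sim N(0,\sigma^2)$. The mechanism that generates $x_t$ is called the *feedback rule*. It is unknown to the analyst. The target is $\theta=D\beta$, where $D\in\mathbb R^{m\times p}$ has full row rank. Two scenarios illustrate the model.

**Scenario 1: Dynamic regression.** The vector $x_t$ contains lags of $y_t$ and of other series. Rows of $D$ may express Granger non-causality or changes of coefficients between regimes. Unit roots and explosive roots are allowed.

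**Scenario 2: Adaptively collected data.** An agent chooses $x_t$ after seeing earlier outcomes, and the agent's policy is not recorded.

### 2.2 Predictable knockoff weights

Let $X^*$ be the projected design of Liu, Sun and Ke (2021). Let $\tilde X$ be a GKnockoff copy with parameter vector $s$, taken in the range of the projection. Then $W=(X^*-\tilde X)\operatorname{diag}(s)^{-1}$ satisfies
$$W^\top X=D,\qquad W^\top W=2\operatorname{diag}(s)^{-1}.\tag{2.1}$$
The first equation removes the nuisance parameters, and the second fixes the law of the noise. Li and Fithian (2021) gave this reading of ordinary knockoffs. We seek weights that nearly solve equations of this form, with the $t$th weight depending only on $x_1,\dots,x_t$.

The first $n_0$ observations form a pilot sample. Put $\hat\Sigma=n_0^{-1}\sum_{t\le n_0}x_tx_t^\top$. If $\hat\Sigma$ is singular, the procedure reports infinite bounds and no discoveries. Otherwise define
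$$\bar x_t=\hat\Sigma^{-1/2}x_t,\qquad G=D\hat\Sigma^{-1}D^\top,\qquad B_*=G^{-1/2}D\hat\Sigma^{-1/2},$$
so that $|B_*|=I_m$.

Fix a target sample size $u>0$, a truncation level $a>0$ and a lag $\ell\ge1$, with $n_0+\ell<n$. Set $B_t=B_*/\ell$ for $n_0<t\le n_0+\ell$. For larger $t$, define
$$w_t=\mathbf 1\{\|\bar x_t\|^2\le a\}\,\big(u|B_{t-\ell}|+aI_m\big)^{-1}B_{t-\ell}\bar x_t,\qquad B_t=B_{t-\ell}-w_t\bar x_t^\top .\tag{2.2}$$
Thus $\ell$ interleaved recursions run in parallel. Write
$$V=\sum_t w_tw_t^\top,\qquad \bar B=\sum_{t=n-\ell+1}^nB_t=B_*-\sum_tw_t\bar x_t^\top .$$
With $\hat\beta$ the least squares estimator from the full sample, our estimator and its remainder factor are
$$\hat\theta=D\hat\beta+G^{1/2}\sum_tw_t(y_t-x_t^\top\hat\beta),\qquad R=\big\|\bar B\hat\Sigma^{1/2}(X^\top X)^{-1/2}\big\|.$$

With a constant in place of $u|B_{t-\ell}|$, recursion (2.2) is essentially that of Deshpande et al. (2018), a damped Kaczmarz iteration (see Strohmer and Vershynin, 2009). The new feature is a ridge term that shrinks with the remaining imbalance. It yields the following result.

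**Theorem 2.1** (*Exact normality*). *For every feedback rule, $V\preceq I_m/u$ and*
$$\Big\|G^{-1/2}(\hat\theta-\theta)-\sum_tw_t\varepsilon_t\Big\|\le R\|\varepsilon\|.\tag{2.3}$$
*Moreover, let $0<u'\le u$ and let $g\sim N(0,I_m)$ be independent of $\mathcal F_n$. Then, given $\mathcal F_{n_0}$,*
$$\xi:=\sum_tw_t\varepsilon_t+\sigma(I_m/u'-V)^{1/2}g\ \sim\ N(0,\sigma^2I_m/u').$$

The vector $g$ plays the role of the dummy observations: it completes the Gram matrix to its prescribed value. Fixing the quadratic variation to restore normality is an old idea; see Lai and Siegmund (1983) and Hadad et al. (2021). The factor $R$ is observable, so the remainder can be accounted for without any assumption on the design.

### 2.3 Confidence bounds and power

Let $m=1$ and $D=d^\top$, and let $\sigma$ be unknown. Fix $0<3\delta<\alpha\le1/2$. With $\tilde\beta$ the least squares estimator from the pilot, define
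$$\bar\sigma^2=\frac{\sum_{t>n_0}(y_t-x_t^\top\tilde\beta)^2}{\chi^2_{n-n_0}(\delta)},\qquad 
H=\bar\sigma\sqrt G\left\{\frac{z_{\alpha-3\delta}}{\sqrt u}+z_\delta\sqrt{\frac1u-V}+R\sqrt{\chi_n^2(1-\delta)}\right\}.$$

**Theorem 2.2** (*Finite-sample coverage*). *For every $\beta$, $\sigma$ and feedback rule,*
$$\Pr(\theta<\hat\theta-H)\le\alpha,\qquad \Pr(\theta>\hat\theta+H)\le\alpha .$$

In particular, rejecting $\theta\le0$ when $\hat\theta>H$ is a test of level $\alpha$. To study power, we let $n\to\infty$ and allow $p$ and $m$ to grow. The next two conditions are used only for this purpose.

**Condition 2.1.** We have $p=o(n_0)$ and $n_0=o(n)$. For some deterministic $\Sigma\succ0$, we have $\max_tE\,x_t^\top\Sigma^{-1}x_t=O(p)$, $\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|=o_P(1)$ and $\|X\Sigma^{-1/2}\|^2=O_P(n)$.

**Condition 2.2.** For a constant $c>0$, with probability tending to one,
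$$E\big[\bar x_t\bar x_t^\top\mathbf 1\{\|\bar x_t\|^2\le a\}\mid x_1,\dots,x_{t-\ell}\big]\succeq cI_p\quad\text{for all }t>n_0+\ell .$$

Condition 2.1 says that the pilot is representative. Condition 2.2 says that no direction of $x_t$ is forced to be small by events $\ell$ periods earlier.

**Remark 2.1.** Let $x_t$ be a centered stationary Gaussian vector autoregression with covariance $\Sigma$ and companion matrix $A$. Suppose $\|\Sigma^{-1/2}A^k\Sigma^{1/2}\|\le C_0\rho_0^k$ for all $k$, with constants $C_0$ and $\rho_0<1$. If $p=o(n)$, both conditions hold with $n_0=\lceil\sqrt{np}\rceil$, $a=144(p+\log n)$ and any $0<c<1-C_0^2\rho_0^{2\ell}$. This is verified in Section S.4.

**Theorem 2.3** (*Power*). *Suppose Conditions 2.1 and 2.2 hold with $\ell$ fixed and $a\log n=o(n)$. Take $u=c'n$ for a constant $0<c'<c$. Then $R=O_P(n^{-k})$ for every fixed $k$. If $m=1$, then with $s_n=\sigma(d^\top\Sigma^{-1}d/u)^{1/2}$,*
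$$(\hat\theta-\theta)/s_n\xrightarrow{d}N(0,1),\qquad H/s_n\xrightarrow{P}z_{\alpha-3\delta}.\tag{2.4}$$

For the autoregressions of Remark 2.1, the requirement $a\log n=o(n)$ follows from $p\log p=o(n)$. Letting $\ell\to\infty$, $c'\to1$ and $\delta\to0$ slowly enough gives the classical length $z_\alpha\sigma(d^\top\Sigma^{-1}d/n)^{1/2}$. No sparsity is needed.

### 2.4 Knockoff filter and FDR control under feedback

Now let $m\le p$ be arbitrary and $\sigma$ known. We wish to select the nonzero coordinates of $\theta$ with false discovery rate (FDR) at most $q$. Fix $0<u'<u$ and $0<\delta<q$. Draw independent $g,g'\sim N(0,I_m)$ and form
$$X^\dagger=\begin{pmatrix}\sqrt{u'}\,G^{-1/2}\\ 0_{m\times m}\end{pmatrix},\qquad 
y^\dagger=\begin{pmatrix}\sqrt{u'}\,\{G^{-1/2}\hat\theta+\sigma(I_m/u'-V)^{1/2}g\}\\ \sigma g'\end{pmatrix}.$$
On the observable event $\mathcal C=\{R\sqrt n\le\delta(1/u'-1/u)^{1/2}\}$, apply the knockoff+ filter to $(X^\dagger,y^\dagger)$ at level $q-\delta$. Outside $\mathcal C$, select nothing.

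**Theorem 2.4** (*FDR control*). *For every $\beta$ and feedback rule, this procedure has FDR at most $q$. Its power is at most $\delta+\Pr(\mathcal C^c)$ below that of the same filter applied to a response drawn from $N(X^\dagger\theta,\sigma^2I_{2m})$.*

Here $X^{\dagger\top}X^\dagger=u'(D\hat\Sigma^{-1}D^\top)^{-1}$ is the GKnockoff Gram matrix of an exogenous design with $X^\top X=u'\hat\Sigma$. Under the assumptions of Theorem 2.3, $\Pr(\mathcal C)\to1$ for any fixed ratio $u'/u<1$.

## 3 High-dimensional inference under feedback

In this section, $p\to\infty$ and $n/(p\log p)\to\gamma<\infty$.

### 3.1 The effective sample size

Once $B_t$ is small, each step of (2.2) multiplies $\|B_t\|^2$ by about $1-1/p$. The remainder is negligible when $\|B_t\|^2$ is well below $1/n$, which takes about $p\log p$ steps. The next theorem makes this precise.

**Theorem 3.1** (*Upper bound*). *Let the $x_t$ be independent $N(0,\Sigma)$ vectors with $\Sigma\succ0$ unknown. Take $m=\ell=1$, $n_0=\lceil\sqrt{np}\rceil$ and $a=p\{1+(\log p)^{-1/5}\}$.*

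*(a) If $\gamma>1$ and $u=c'n$ with $0<c'<1-1/\gamma$, then (2.4) holds.*

*(b) If $0<\gamma\le1$ and $u=p$, then $H\le\sigma(d^\top\Sigma^{-1}d)^{1/2}p^{-\gamma/2+o_P(1)}$.*

Take $\Sigma=I$, $\sigma=1$ and $\gamma>1$, and let $c'\to1-1/\gamma$ and $\delta\to0$ slowly. The power of our test against $\beta_1=h/\sqrt n$ then tends to
$$\Phi\big(h\sqrt{1-1/\gamma}-z_\alpha\big).\tag{3.1}$$

### 3.2 Lower bounds

Let $\mathcal N$ be the class of feedback rules under which $x_t$, given the past, is centered Gaussian with covariance within $1/\log p$ of $I_p$ in operator norm. Let $E_\beta$ denote expectation when the $x_t$ are independent $N(0,I_p)$ vectors, independent of the errors.

**Theorem 3.2** (*Lower bound*). *Let $\sigma=1$ be known. Let $\phi_n$ be tests, possibly randomized, whose rejection probability is at most $\alpha+o(1)$ uniformly over all $\beta$ with $\beta_1\le0$ and all rules in $\mathcal N$.*

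*(a) If $\gamma\ge1$, then for every $h>0$,*
$$\limsup_n\ \inf_{\beta:\,\beta_1\ge h/\sqrt n}E_\beta\phi_n\le\Phi\big(h\sqrt{1-1/\gamma}-z_\alpha\big).$$

*(b) If $0\le\gamma<1$, then for every $\epsilon'>0$,*
$$\limsup_n\ \inf_{\beta:\,\beta_1\ge p^{-\gamma/2-\epsilon'}}E_\beta\phi_n\le\alpha .$$

Part (a) matches (3.1), and part (b) matches Theorem 3.1(b). Together with Theorem 2.3, they show that a test valid under all feedback can attain the classical local power if and only if $n/(p\log p)\to\infty$.

The obstruction is not a lack of exploration, since every rule in $\mathcal N$ is nearly isotropic. The loss is incurred even on data with no feedback at all. When $p$ is proportional to $n$, part (b) rules out every polynomial rate. Some restriction on the feedback, such as that of Mikusheva and Sølvsten (2025), is therefore necessary for root-$n$ inference in that regime.

## 4 Conclusion

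We built predictable weights, which resemble those of the generalized knockoff, and used them for finite-sample inference under arbitrary feedback. Matching bounds show that such validity costs $p\log p$ observations. The sharp constant is established for a single contrast and Gaussian regressors. The finite-sample guarantees require Gaussian errors with constant variance, and the FDR result also requires that variance to be known. The lower bounds extend to every larger model, but they do not apply when the analyst knows the feedback rule.

## Supplementary Material

### S.1 A useful lemma

We use two standard facts (Bhatia, 1997). The square root is operator monotone, and $\operatorname{tr}e^{A+B}\le\operatorname{tr}(e^Ae^B)$ for symmetric $A,B$ (the Golden–Thompson inequality). The dilation in part (c) is a familiar device from matrix concentration (Tropp, 2015).

**Lemma S.1.** *Let $A\in\mathbb R^{m\times p}$ and $M=|A|$, and write $A=MU$ with $UU^\top=I_m$. For $\|x\|^2\le a$, put*
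$$z=Ux,\qquad\omega=(M+aI)^{-1}Ax,\qquad A_+=A-\omega x^\top,\qquad M_+=|A_+|.$$

*(a) $M_+\preceq M-\omega\omega^\top$.*

*(b) If $m=1$, then*
$$M_+^2e^{M_+/a}\le M^2e^{(M-z^2)/a},\qquad \omega^2\ge M-M_+-\frac{3a}2\log\frac{M+a}{M_++a}.$$

*(c) Let $0<\epsilon\le1/10$, $C=\cosh(\epsilon M/a)-I$ and $\Psi(A)=2\operatorname{tr}C$. Then*
$$\Psi(A_+)\le\Psi(A)-\frac{2\epsilon(1-4\epsilon)}a\,z^\top Cz .$$

**Proof.** Let $F=M(M+aI)^{-1}$, so that $\omega=Fz$ and $\|\omega\|^2\le\|z\|^2\le a$. Since $Ax=(M+aI)\omega$,
$$M_+^2=M^2-M\omega\omega^\top-\omega\omega^\top M-(2a-\|x\|^2)\omega\omega^\top.\tag{S.1}$$

(a) By (S.1), $M_+^2\preceq(M-\omega\omega^\top)^2$. Also $\omega\omega^\top\preceq aF^2\preceq M/4$, so $M-\omega\omega^\top\succeq0$. Now take square roots.

(b) Put $s=z^2(2M+a)/(M+a)^2\le1$. By (S.1), $M_+^2\le M^2(1-s)$, and hence $M_+\le M(1-s/2)$. The first claim follows from
$$s\Big(1+\frac M{2a}\Big)=\frac{z^2}a\cdot\frac{(2M+a)(M+2a)}{2(M+a)^2}\ge\frac{z^2}a .$$
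Next, (S.1) gives $M^2-M_+^2\le2(M+a)\omega^2$, and $M_+\ge M-|\omega|\|x\|\ge M-a$. Therefore
$$\omega^2\ge(M-M_+)\Big\{1-\frac{3a}{2(M+a)}\Big\}.$$
The second claim follows because $(M-M_+)/(M+a)\le\log\{(M+a)/(M_++a)\}$.

(c) Let $\vartheta=\epsilon/a$ and $\mathcal H(A)=\begin{pmatrix}0&A\\A^\top&0\end{pmatrix}$. Then
$$e^{\vartheta\mathcal H(A)}=\begin{pmatrix}I+C&\sinh(\vartheta M)U\\U^\top\sinh(\vartheta M)&I+U^\top CU\end{pmatrix},$$
whose trace is $m+p+\Psi(A)$. The matrix $Y=\vartheta\mathcal H(\omega x^\top)$ has norm at most $\epsilon$, so $e^{-Y}\preceq I-Y+\frac34Y^2$. By the Golden–Thompson inequality,
$$\begin{aligned}\Psi(A_+)-\Psi(A)&\le-2\vartheta\,\omega^\top\sinh(\vartheta M)z+\tfrac34\vartheta^2\big\{\|x\|^2\omega^\top(I+C)\omega+\|\omega\|^2(\|x\|^2+z^\top Cz)\big\}\\
&\le-2\vartheta\,z^\top\big\{F\sinh(\vartheta M)-\tfrac34\epsilon F^2-\tfrac34\epsilon C\big\}z .\end{aligned}$$
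The matrices in braces are functions of $M$, so it suffices to compare eigenvalues. Let $s>0$ be an eigenvalue of $\vartheta M$ and put $k=s+\epsilon$. The corresponding eigenvalue of $F$ is $s/k$. Using $s\coth(s/2)\ge\max(2,s)$ and $\cosh s-1\ge s^2/2$, we get
$$\frac{(s/k)\sinh s-\frac34\epsilon(s/k)^2}{\cosh s-1}\ge\frac{\max(2,s)}k-\frac{3\epsilon}{2k^2}.$$
The right side is at least $1-5\epsilon/2$ if $s\ge1$. It is at least $1/(2k)\ge1$ if $k\le1/2$, and at least $1.7/1.1$ if $1/2<k\le1.1$. Hence the matrix in braces dominates $(1-4\epsilon)C$. ∎

We apply the lemma with $A=uB_{t-\ell}$ and $x=\bar x_t$, so that $\omega=uw_t$ and $A_+=uB_t$. A truncated step corresponds to $x=0$.

### S.2 Proofs of Theorems 2.1, 2.2 and 2.4

**Proof of Theorem 2.1.** Each of the $\ell$ recursions starts from $M=(u/\ell)I$. Summing Lemma S.1(a) gives $u^2V\preceq uI$. By the definition of $\bar B$,
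$$G^{-1/2}(\hat\theta-\theta)=\sum_tw_t\varepsilon_t+\bar B\hat\Sigma^{1/2}(\hat\beta-\beta).$$
Since $\|(X^\top X)^{1/2}(\hat\beta-\beta)\|\le\|\varepsilon\|$, this proves (2.3).

Fix $s\in\mathbb R^m$. As $w_t$ is $\mathcal F_{t-1}$-measurable,
$$Z_t=\exp\Big\{\mathrm i\sum_{k\le t}s^\top w_k\varepsilon_k+\frac{\sigma^2}2\sum_{k\le t}(s^\top w_k)^2\Big\}$$
is a bounded martingale with $Z_{n_0}=1$. Moreover $E[e^{\mathrm is^\top\xi}\mid\mathcal F_n]=Z_ne^{-\sigma^2\|s\|^2/(2u')}$. Conditioning on $\mathcal F_{n_0}$ gives the claimed law. ∎

**Proof of Theorem 2.2.** For $t>n_0$, we have $y_t-x_t^\top\tilde\beta=\varepsilon_t+c_t$ with $c_t$ measurable with respect to $\mathcal F_{t-1}$. Given $\mathcal F_{t-1}$, the variable $(\varepsilon_t+c_t)^2$ is stochastically at least $\sigma^2\chi_1^2$. Replacing the terms one at a time, starting from the last, shows that their sum is stochastically at least $\sigma^2\chi^2_{n-n_0}$. Hence $\Pr(\bar\sigma<\sigma)\le\delta$.

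Apply Theorem 2.1 with $u'=u$. The events
$$\xi\le\sigma z_{\alpha-3\delta}/\sqrt u,\qquad -g\le z_\delta,\qquad\|\varepsilon\|^2\le\sigma^2\chi_n^2(1-\delta),\qquad\sigma\le\bar\sigma$$
hold together with probability at least $1-\alpha$. On their intersection, (2.3) gives $\hat\theta-\theta\le H$. The other side is symmetric. ∎

**Proof of Theorem 2.4.** Let $y^\circ$ be $y^\dagger$ with $G^{-1/2}\hat\theta$ replaced by $G^{-1/2}\theta+\sum_tw_t\varepsilon_t$. Given $\mathcal F_{n_0}$, the matrix $X^\dagger$ is fixed, and Theorem 2.1 gives $y^\circ\sim N(X^\dagger\theta,\sigma^2I_{2m})$.

Barber and Candès (2015, Theorem 2) proved that knockoff+ controls the FDR at its nominal level for a fixed full-rank design with $2m$ rows, $m$ columns and i.i.d. Gaussian errors. So the filter applied to $y^\circ$ has FDR at most $q-\delta$.

Given $\mathcal F_n$, the vectors $y^\dagger$ and $y^\circ$ are Gaussian with the same covariance. By (2.3) and $V\preceq I/u$, the Mahalanobis distance between their means is at most $R\|\varepsilon\|/\{\sigma(1/u'-1/u)^{1/2}\}$. This also bounds their total variation distance. On $\mathcal C$ it is at most $\delta\|\varepsilon\|/(\sigma\sqrt n)$, whose expectation is at most $\delta$. Both claims follow, because the false discovery proportion and the proportion of signals selected lie in $[0,1]$. ∎

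### S.3 Proofs of Theorems 2.3 and 3.1

Let $b_n=\sum_{t>n-\ell}\|B_t\|$. Since $X^\top X\succeq n_0\hat\Sigma$, we have $R\le b_n/\sqrt{n_0}$.

**Lemma S.2.** *Under Condition 2.1, $\bar\sigma/\sigma\to1$ in probability. If also $m=1$, $\ell a/u\to0$ and $b_n^2un/n_0=o_P(1)$, then (2.4) holds.*

**Proof.** The vectors $\Sigma^{-1/2}x_t\varepsilon_t$ are martingale differences, so $E\|\sum_{t\le n_0}\Sigma^{-1/2}x_t\varepsilon_t\|^2=O(\sigma^2n_0p)$. Hence $\|\Sigma^{1/2}(\tilde\beta-\beta)\|^2=O_P(\sigma^2p/n_0)$ and $\|X(\tilde\beta-\beta)\|^2=o_P(n\sigma^2)$. This proves the first claim.

In our applications $u\to\infty$, so $b_n=o_P(1)$; we assume this here. Summing the second inequality of Lemma S.1(b) gives
$$0\le1-uV\le b_n+\frac{3\ell a}{2u}\log\Big(1+\frac u{\ell a}\Big)=o_P(1).$$
Also $R\sqrt{nu}=o_P(1)$ and $G/(d^\top\Sigma^{-1}d)\to1$ in probability. Now (2.4) follows from Theorem 2.1 with $u'=u$ and the definition of $H$. ∎

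**Proof of Theorem 2.3.** Choose $\epsilon\le1/10$ with $(1-4\epsilon)c>c'$, and consider one of the $\ell$ recursions. Whenever the inequality in Condition 2.2 holds at time $t$, Lemma S.1(c) gives
$$E[\Psi(uB_t)\mid x_1,\dots,x_{t-\ell}]\le\{1-\epsilon(1-4\epsilon)c/a\}\,\Psi(uB_{t-\ell}).$$
Whether it holds is determined by $x_1,\dots,x_{t-\ell}$. Initially $\Psi\le me^{\epsilon u/(\ell a)}$, and the recursion makes $(1-o(1))n/\ell$ steps. Let $\mathcal E$ be the event in Condition 2.2. At the last step of the recursion,
$$E[\Psi(uB_t)\mathbf 1_{\mathcal E}]\le m\exp\Big[-\frac{\epsilon n}{\ell a}\{(1-4\epsilon)c-c'-o(1)\}\Big].$$
This is smaller than every power of $1/n$. Since $\Psi(uB)\ge(\epsilon u/a)^2\|B\|_F^2$, we get $b_n=O_P(n^{-k})$ for every $k$. Lemma S.2 completes the proof. ∎

**Proof of Theorem 3.1.** By Section S.4, Condition 2.1 holds and the relative error of $\hat\Sigma$ is $O_P(\sqrt{p/n_0})=O_P\{(\log p)^{-1/4}\}$. Gaussian norm concentration then shows that no step is truncated, with probability tending to one.

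In Lemma S.1, $z_t=U_{t-1}\bar x_t$ for a unit row vector $U_{t-1}$ determined by earlier regressors. Given these regressors, $z_t$ is centered Gaussian with variance at least $\lambda_{\min}(\hat\Sigma^{-1}\Sigma)=1-o_P(1)$. After division by their conditional standard deviations, the $z_t$ are independent standard normal variables. Thus $\sum_tz_t^2\ge(1-o_P(1))n$, and Lemma S.1(b) gives
$$b_n^2\le\exp\Big\{\frac{u-\sum_tz_t^2}a\Big\}\le p^{-\gamma(1-u/n)+o_P(1)}.$$

In case (a), $\gamma(1-c')>1$ and $un/n_0=p^{1+o(1)}$, so Lemma S.2 applies. In case (b), the three terms in braces in $H$ are $O(p^{-1/2})$, $O(p^{-1/2})$ and at most $p^{-\gamma/2+o_P(1)}$. Since $\bar\sigma/\sigma$ and $G/(d^\top\Sigma^{-1}d)$ tend to one in probability, the claim follows. ∎

### S.4 Discussion of Remark 2.1

We use the Hanson–Wright inequality (Rudelson and Vershynin, 2013). For a standard Gaussian vector $x$ and a fixed matrix $J$,
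$$\Pr(|x^\top Jx-\operatorname{tr}J|>t)\le2\exp\{-c_0\min(t^2/\|J\|_F^2,\ t/\|J\|)\},$$
where $c_0>0$ is an absolute constant.

We may take $\Sigma=I$. For a unit vector $v$, the autocovariances of $v^\top x_t$ are bounded by $C_0\rho_0^{|k|}$. The covariance matrix of this sequence therefore has bounded norm. The Hanson–Wright inequality and a union bound over a $1/4$-net of size at most $9^p$ show that the sample covariance of $k\ge p$ consecutive rows is within $O_P(\sqrt{p/k})$ of $I$. This gives Condition 2.1.

Given $x_1,\dots,x_{t-\ell}$, the vector $x_t$ is $N(A^\ell x_{t-\ell},\,I-A^\ell A^{\ell\top})$. Here $\|A^\ell\|\le\min(1,C_0\rho_0^\ell)$. With probability at least $1-1/n$, every row has norm at most $\sqrt p+2\sqrt{\log n}$. When $x_{t-\ell}$ obeys this bound, the conditional probability that $\|x_t\|>2\sqrt p+6\sqrt{\log n}$ is at most $n^{-8}$. If $\hat\Sigma\succeq I/2$, truncation occurs only on this last event. By the Cauchy–Schwarz inequality, it changes the conditional second moment by $O(an^{-4})$. This gives Condition 2.2.

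### S.5 Proof of Theorem 3.2

Fix $\epsilon\in(0,1/10)$ and put
$$\tau^2=p^{-1-\epsilon},\qquad\eta=p^{-\epsilon/2},\qquad L=\log p .$$
The proof rests on the following result.

**Proposition S.1.** *Let $T\le p\log p$, let $S_0$ be symmetric with $\|S_0-I\|\le\eta/2$, and suppose*
$$\|\beta_0'-\beta_0\|^2e^{T/p}\le p^{-4\epsilon}.$$
*Let $P$ be the law of $T$ observations when $\beta\sim N(\beta_0,\tau^2S_0)$ and the regressors are i.i.d. $N(0,I)$, independent of $\beta$ and the errors. One can assign a rule in $\mathcal N$ to each $\beta$ with the following property. The law $Q$ of the observations when $\beta\sim N(\beta_0',\tau^2S_0)$ satisfies $\mathrm{TV}(P,Q)\to0$ as $p\to\infty$, uniformly in $T,S_0,\beta_0,\beta_0'$.*

#### S.5.1 The feedback rule

Divide the responses by $\tau$. The parameter becomes $b=\beta/\tau$, and the error variance becomes $\varsigma=\tau^{-2}=p/\eta^2$. Below, $C$ and the constants in $O(\cdot)$ are absolute, and $p$ is large. A quantity is *negligible* if it is $O(e^{-c_1L^2})$ for some $c_1>0$.

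We maintain two Gaussian laws, both functions of the observed history. The first, $N(\nu,S)$, is the posterior of $b$ under $P$. The second, $\pi=N(\nu',S')$, starts at $N(\beta_0'/\tau,S_0)$ and will approximate the posterior under $Q$. Define
$$\mu=\nu'-\nu,\qquad K=S'^{-1}-S^{-1},\qquad\rho=\operatorname{tr}S,\qquad\rho'=\operatorname{tr}S',$$
$$r=\frac{\rho'}\rho,\qquad\psi=1-r,\qquad\kappa=\frac{\|\mu\|^2}\rho,\qquad\lambda=\frac{\kappa+\psi}{r\rho'},\qquad\tilde S=(S'^{-1}+\lambda I)^{-1}.$$

Call the state *regular* if $\|S-I\|\le\eta$, $\|K\|\le\eta$ and $\|\mu\|\le\eta\sqrt p$. In a regular state, $S'$ and $\tilde S$ are $I+O(\eta)$, and
$$\psi=O(\eta),\qquad\kappa=O(\eta^2),\qquad\lambda=O(\eta/p),\qquad\operatorname{tr}\tilde S=\rho'+O(\eta).$$

For a given $b$, put
$$\Delta=b-\nu',\qquad s_1=\mu^\top\Delta/\rho,\qquad s_2=\|\Delta\|^2/\rho'-1 .$$
Call $b$ *typical* if $|s_1|\le L\eta/\sqrt p$ and $|s_2|\le L/\sqrt p$. Call $x$ *typical* if
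$$\big|\|x\|^2-p\big|,\ |x^\top Sx-\rho|\le L\sqrt p,\qquad |x^\top(S-\tilde S)x-\operatorname{tr}(S-\tilde S)|,\ |x^\top\mu|,\ |x^\top\tilde S\mu|\le L\eta\sqrt p .$$
In a regular state, atypical $b$ have negligible probability under $\pi$, and atypical $x$ have negligible probability under $N(0,I)$. Both facts follow from Gaussian tails and the Hanson–Wright inequality. We say that the history *stops* when a regressor is atypical or the state ceases to be regular.

If the history has not stopped and $b$ is typical, the rule draws $x$ from the centered Gaussian law with precision matrix
$$\Omega=I+\frac{(\Delta+\mu)(\Delta+\mu)^\top}\rho-\frac{\Delta\Delta^\top}{\rho'}.$$
Otherwise it draws $x\sim N(0,I)$. In the first case,
$$\Omega-I=(\mu\Delta^\top+\Delta\mu^\top+\mu\mu^\top)/\rho-\psi\Delta\Delta^\top/\rho'$$
has rank at most two and norm $O(\eta)$. So the rule belongs to $\mathcal N$. As in iterative proportional fitting, the tilt is designed to exchange one marginal law of $x^\top b$ for another.

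Let $k(x\mid b)$ be the density of this draw relative to $N(0,I)$. The identity $\det(I+ff^\top-hh^\top)=(1+\|f\|^2)(1-\|h\|^2)+(f^\top h)^2$ gives
$$\det\Omega=r+2s_1-(\kappa+\psi)s_2+s_1^2/r .$$
Expanding the logarithm shows that, for typical $b$ and all $x$,
$$k(x\mid b)=\tilde k(x\mid b)\{1+O(L^2\eta^2/p)\},\tag{S.2}$$
where
$$\tilde k(x\mid b)=\exp\Big\{\frac{\mu^\top\Delta}{\rho'}-\frac\lambda2(\|\Delta\|^2-\rho')\Big\}\,\frac{\varphi_\rho(x^\top\Delta+x^\top\mu)}{\varphi_{\rho'}(x^\top\Delta)}.\tag{S.3}$$

The logarithm of $\tilde k$ is quadratic in $b$. After observing $(x,y)$ with $x$ typical, we update $\pi$ to the Gaussian law
$$\pi_+(db)\propto\tilde k(x\mid b)\,\varphi_\varsigma(y-x^\top b)\,\pi(db).$$
If $x$ is atypical, we set $\pi_+=\pi$. Completing the square gives, for typical $x$ and with $\hat e=y-x^\top\nu$,
$$K_+=K+\lambda I-\frac\psi{\rho'}xx^\top,\tag{S.4}$$
$$\mu_+=\mu+S'_+\Big\{\frac\mu{\rho'}-\Big(\frac1\rho+\frac1\varsigma\Big)xx^\top\mu\Big\}+(S'_+-S_+)\frac{x\hat e}\varsigma .\tag{S.5}$$

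#### S.5.2 Some useful lemmas for Proposition S.1

**Lemma S.3.** *Under $P$, the probability that the history stops by time $T$ tends to zero.*

**Proof.** Let $W=\|\mu\|^2+\|K\|_F^2$. We first show that, from a regular state,
$$E_P[W_+\mathbf 1\{x\text{ typical}\}]\le\Big(1+\frac{1+C\eta}p\Big)W.\tag{S.6}$$
Since $S-S'=SKS'$, we have
$$\psi^2\le(1+C\eta)\|K\|_F^2/p,\qquad\kappa\le CW/p,\qquad\lambda^2\le CW/p^3.\tag{S.7}$$

Consider the increment in (S.4) for $x\sim N(0,I)$. Its mean is $(\kappa+\psi^2)I/(r\rho')$. The inner product of this mean with $K$ is $O(\eta W/p)$, because $|\operatorname{tr}K|\le\eta p$. The expected squared Frobenius norm of the increment is
$$\lambda^2p-\frac{2\lambda\psi p}{\rho'}+\frac{\psi^2p(p+2)}{\rho'^2}\le\frac{1+C\eta}p\|K\|_F^2+\frac{CW}{p^2}.$$

Write (S.5) as $\mu_+=\mu+d_1+d_2$, where $d_2$ is the last term. For typical $x$,
$$S'_+=\{\tilde S^{-1}+(1/\varsigma-\psi/\rho')xx^\top\}^{-1}=I+O(\eta),$$
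and $S'_+x$ equals $\tilde Sx$ times a scalar $1+O(\eta)$. Hence
$$\mu^\top d_1=\frac{1+O(\eta)}p\|\mu\|^2-\frac{1+O(\eta)}p(x^\top\mu)(x^\top\tilde S\mu),\qquad
\|d_1\|\le\frac{C\|\mu\|}p+\frac{(1+C\eta)|x^\top\mu|}{\sqrt p}.$$
Now $E(x^\top\mu)(x^\top\tilde S\mu)=\{1+O(\eta)\}\|\mu\|^2$, and atypical $x$ contribute a negligible multiple of $\|\mu\|^2$. With expectations restricted to typical $x$, it follows that
$$E\,\mu^\top d_1=O(\eta\|\mu\|^2/p),\qquad E\|d_1\|^2\le(1+C\eta)\|\mu\|^2/p .$$

Given a typical $x$, the variable $\hat e$ has mean zero and variance at most $2\varsigma$. Also $S_+-S'_+=S'_+K_+S_+$, and $S_+x$ is $Sx$ times a scalar in $(0,1]$. Thus
$$\|(S'_+-S_+)x\|\le C\|KSx\|+C(|\lambda|+|\psi|)\sqrt p .$$
By (S.7), $E\|d_2\|^2\le CW/\varsigma=C\eta^2W/p$, and the cross terms involving $d_2$ vanish. This proves (S.6).

Initially $W_0=\|\beta_0'-\beta_0\|^2/\tau^2\le p^{1-3\epsilon}e^{-T/p}$, and the state is regular. Apply the maximal inequality for nonnegative supermartingales to (S.6). With probability $1-o(1)$, no regressor is atypical up to the stopping time, and
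$$W_t\le p^\epsilon W_0e^{(1+C\eta)T/p}\le2p\eta^4$$
for all $t\le T$ up to and including that time. Also $\|\sum_{t\le T}x_tx_t^\top\|\le CpL$ with probability $1-o(1)$.

On these events, (S.7) gives $|\psi|\le C\eta^2$ and $|\lambda|\le C\eta^2/p$ at every step. Summing (S.4) yields $\|K_t\|\le C\eta^2L$. Since $S_t^{-1}=S_0^{-1}+\sum_{s\le t}x_sx_s^\top/\varsigma$, we also have $\|S_t-S_0\|\le C\eta^2L$. Finally, $\|\mu_t\|\le2\eta^2\sqrt p$. So every state reached is regular, and the history does not stop. ∎

In a regular state, let $\Pi$ be the law of $(b,x,y)$ when $b\sim\pi$ and $(x,y)$ follows the rule. Let $\Pi^{xy}$ be its $(x,y)$-marginal. Let $f$ be the density of $\Pi^{xy}$ relative to the one-step law under $P$. Put $\delta_p=L^6\eta^2/p$.

**Lemma S.4.** *In every regular state,*
$$\mathrm{TV}(\Pi,\ \Pi^{xy}\otimes\pi_+)\le C\delta_p,\qquad E_P(\sqrt f-1)^2\le C\delta_p .$$

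**Proof.** Let $\tilde\Pi$ be the measure obtained from $\Pi$ by replacing $k$ with $\tilde k\,\mathbf 1\{x\text{ typical}\}$. We first show that
$$\|\Pi-\tilde\Pi\|_1\le C\delta_p.\tag{S.8}$$
Where $b$ and $x$ are both typical, this follows from (S.2). Three remaining masses are negligible.

- The $\Pi$-mass of atypical $b$ equals its mass under $\pi$.
- For typical $b$, the density $k(\cdot\mid b)$ has bounded second moment under $N(0,I)$, because $\Omega-I$ has rank at most two and norm $O(\eta)$. By the Cauchy–Schwarz inequality, the $\Pi$-mass of atypical $x$ is negligible.
- For typical $x$, expanding (S.3) gives $\log\tilde k\le CL\eta\{1+\|\Delta\|^2/p+(x^\top\Delta)^2/p\}$. Thus $\int\tilde k^2d\pi\le C$. By the Cauchy–Schwarz inequality, the $\tilde\Pi$-mass of atypical $b$ is negligible.

This proves (S.8). By construction $\tilde\Pi=\tilde\Pi^{xy}\otimes\pi_+$, so the first claim follows from the triangle inequality.

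Let $\tilde f$ be the density of $\tilde\Pi^{xy}$ relative to the one-step law under $P$. The exponential factor in (S.3) turns $\pi$ into $Z\cdot N(\nu'+\tilde S\mu/\rho',\tilde S)$, where
$$2\log Z=\lambda\rho'-\log\det(I+\lambda S')+\mu^\top\tilde S\mu/\rho'^2=O(\eta^2/p).$$
Fix a typical $x$ and put
$$v=x^\top Sx,\qquad v'=x^\top\tilde Sx,\qquad g=x^\top\mu,\qquad\tilde g=x^\top\tilde S\mu/\rho' .$$
The variable $\zeta=x^\top(b-\nu)$ is $N(0,v)$ under $P$, and $N(g+\tilde g,v')$ under the tilted law. In both models $\hat e$ is $\zeta$ plus an independent $N(0,\varsigma)$ error. Therefore
$$\tilde f=Z\,E_P[\Lambda(\zeta)\mid x,y],\qquad\Lambda(\zeta)=\frac{\varphi_{v'}(\zeta-g-\tilde g)}{\varphi_{\rho'}(\zeta-g)}\cdot\frac{\varphi_\rho(\zeta)}{\varphi_v(\zeta)}.$$
With $\iota=1/\rho-1/v$ and $\iota'=1/\rho'-1/v'$,
$$2\log\Lambda=\log\frac{\rho'v}{\rho v'}+(\iota'-\iota)\zeta^2+\iota'(g^2-2g\zeta)+\frac{2\tilde g(\zeta-g)-\tilde g^2}{v'}.$$

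Typicality gives $v-\rho=O(L\sqrt p)$ and $(v'-\rho')-(v-\rho)=O(L\eta\sqrt p)$. Since $\rho'-\rho=O(\eta p)$, we obtain
$$\frac{v'}{\rho'}-\frac v\rho=O(L\eta p^{-1/2}),\qquad\iota'=O(Lp^{-3/2}),\qquad\iota'-\iota=O(L\eta p^{-3/2}).$$
Also $g=O(L\eta\sqrt p)$ and $\tilde g=O(L\eta/\sqrt p)$. Consequently
$$|\log(Z\Lambda)|\le CL^3\eta p^{-1/2}(1+\zeta^2/p).$$
By Jensen's inequality, $E_P[(\tilde f-1)^2\mid x]\le E_P[(Z\Lambda-1)^2\mid x]\le C\delta_p$. For atypical $x$ we have $\tilde f=0$, which contributes a negligible amount. The second claim now follows from (S.8) and
$$(\sqrt f-1)^2\le2|f-\tilde f|+2(\tilde f-1)^2.\qquad∎$$

#### S.5.3 Proof of Proposition S.1

Record each history only up to its stopping time. Let $\bar Q$ be the law of the history when every new observation is drawn from the current $\Pi^{xy}$.

Compare two joint laws of $b$ and the history at time $t$. The first is the one that defines $Q$. In the second, the history follows $\bar Q$ and $b$ is then drawn from the current $\pi$. They agree at time zero. Applying one step of the rule to both cannot increase their total variation distance. By Lemma S.4, restoring the form of the second law then costs at most $C\delta_p$. Hence the stopped histories under $Q$ and $\bar Q$ differ in total variation by at most $CT\delta_p\le CL^7\eta^2\to0$.

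By Lemma S.4 again, $E_P\sqrt f\ge1-C\delta_p$ at each step. The Hellinger affinity of the stopped histories under $\bar Q$ and $P$ is therefore at least $(1-C\delta_p)^T\to1$. By Lemma S.3, the history does not stop, with $P$-probability tending to one. Thus $\mathrm{TV}(P,Q)\to0$. ∎

#### S.5.4 Proof of Theorem 3.2

We begin with (b). Choose $\epsilon\in(0,1/10)$ with $3\epsilon\le\epsilon'$ and $\gamma+6\epsilon<1$. Put $\theta_0=p^{-\gamma/2-3\epsilon}$, so that $\tau=o(\theta_0)$. Apply Proposition S.1 with $T=n$, $S_0=I$, $\beta_0=2\theta_0e_1$ and $\beta_0'=-\theta_0e_1$. Its hypothesis holds because $9\theta_0^2e^{n/p}=p^{-6\epsilon+o(1)}$.

With probability tending to one, $\beta_1\ge\theta_0$ under the first prior and $\beta_1\le0$ under the second. Hence
$$\inf_{\beta_1\ge\theta_0}E_\beta\phi_n\le E_P\phi_n+o(1)\le E_Q\phi_n+o(1)\le\alpha+o(1).$$

For (a), fix $\epsilon\in(0,1/10)$. Put $T=\lfloor(1-5\epsilon)p\log p\rfloor$ and $N=n-T$. Choose $\omega_n$ with $\tau\ll\omega_n\ll n^{-1/2}$. Use the alternative prior $N((h/\sqrt n+\omega_n)e_1,\tau^2I)$ and the null prior $N(-\omega_ne_1,\tau^2I)$. Each gives probability $1-o(1)$ to its hypothesis. In both models, draw the first $N$ regressors independently from $N(0,I)$, and let $X_N$ be their matrix.

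After $N$ observations, the two posteriors have the common covariance $\tau^2S_0$, where $S_0=(I+\tau^2X_N^\top X_N)^{-1}$. Their means differ by $(h/\sqrt n+2\omega_n)S_0e_1$, whose squared norm is $O(1/n)$. With probability tending to one, $\|S_0-I\|=O(\eta^2L)\le\eta/2$. On this event, Proposition S.1 applies to the last $T$ observations, and we use its rule in the null model. Off this event we continue with independent regressors.

Let $\bar\phi_n$ be the conditional expectation of $\phi_n$ given the first $N$ observations, computed in the alternative model. It has the same average power as $\phi_n$. By Proposition S.1, its expectation in the null model is at most $\alpha+o(1)$.

Given $X_N$, the first $N$ responses are Gaussian in both models, with common covariance $I+\tau^2X_NX_N^\top\succeq I$. Their means differ by a vector of norm $h\sqrt{N/n}+o_P(1)$. Apply the Neyman–Pearson lemma given $X_N$, and average using the concavity of $s\mapsto\Phi\{c+\Phi^{-1}(s)\}$ for $c\ge0$. The average power is then at most
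$$\Phi\big(h\sqrt{N/n}-z_\alpha\big)+o(1).$$
Since $N/n\to1-(1-5\epsilon)/\gamma$, letting $\epsilon\to0$ completes the proof. ∎
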